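\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tb}{\overline{\operatorname{tb}}}
\DeclareMathOperator{\sw}{SW}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\title{Infinite families of exotic knot traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many knots in $S^3$ whose $0$-traces are all homeomorphic, with no two diffeomorphic. A single 2-handle attached to the 4-ball is therefore enough to produce an infinite exotic family. The knots can be taken to be topologically slice, and their traces to be Stein fillings of one contact structure on a hyperbolic 3-manifold. The proof adapts the torus twisting argument that Hayden, Kim, Miller, Park, and Sundberg used to distinguish Seifert surfaces in the 4-ball.
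\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The \emph{$n$-trace} of a knot $K\subset S^3$ is the 4-manifold obtained by attaching an $n$-framed 2-handle to $B^4$ along $K$. Akbulut \cite{akbulut} found two traces that are homeomorphic but not diffeomorphic. Since exotic structures in dimension four so often come in infinite families, his example raises the following question.

\begin{question*}
Can infinitely many knots have traces that are homeomorphic but pairwise non-diffeomorphic?
\end{question*}

Many exotic pairs of traces are now known \cite{kalmar-stipsicz,yasui,hmp,ren-willis,hom-wan,sinha-tsypin}. Infinite exotic families of compact 4-manifolds with small homology are also known, but their constructions use several handles \cite{gompf:nuclei,akbulut-yasui,gompf:corks,akbulut-ruberman}. There are even infinite families of knots with a common surgery \cite{osoinach}, although the standard examples turn out to have diffeomorphic traces \cite{ajot,ajlo}. To our knowledge, the question has remained open for every framing. We answer it affirmatively.

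\begin{theorem}\label{thm:main}
There are infinitely many knots in $S^3$ whose $0$-traces are pairwise homeomorphic and pairwise non-diffeomorphic.
\end{theorem}

No smaller handle decomposition could work, since attaching a single handle of any other index to $B^4$ has at most one oriented outcome. The construction is flexible, and it gives some control over the knots and their common boundary.

\begin{theorem}\label{thm:slice}
The knots in Theorem~\ref{thm:main} can be chosen to have Alexander polynomial $1$, and hence to be topologically slice, and to have a hyperbolic 3-manifold $Y$ as their common $0$-surgery.
\end{theorem}

Akbulut and Yasui \cite{akbulut-yasui} found contact 3-manifolds with infinitely many exotic simply connected Stein fillings with $b_2=2$. Our examples show that such fillings can be knot traces.

\begin{theorem}\label{thm:stein}
In Theorem~\ref{thm:slice}, we can also arrange that all of the traces are Stein fillings of a single contact structure on $Y$.
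\end{theorem}

The method comes from the work of Hayden, Kim, Miller, Park, and Sundberg \cite[\S4.2]{hkmps} on Seifert surfaces. They twist a surface along a torus and recognize the effect on the double branched cover as a torus surgery. They then show that a different surgery on the same torus gives a manifold that embeds in a K\"ahler surface. The Morgan--Mrowka--Szab\'o formula forces the Seiberg--Witten invariants to grow linearly with the number of twists. This distinguishes their surfaces rel.\ boundary, although the surfaces are freely isotopic. In a second example they attach a band that crosses the twisting torus, and so turn a relative distinction into an absolute one.

We apply both ideas to a handlebody $R$ with one 1-handle and one 2-handle, attaching a further 2-handle in place of their band. The new point is that the twist preserves a second torus in $\partial R$, and that every curve meeting this torus once cancels the 1-handle. The attaching curve can thus be complicated enough to make the new boundary hyperbolic, while all of its twisted images still give knot traces. Using a hyperbolic boundary to pass from relative to absolute exotica is an idea of Akbulut and Ruberman \cite{akbulut-ruberman}; see also \cite[\S3.5]{hkmps}.

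\subsection*{Organization}
Section~\ref{sec:constructions} reviews earlier constructions, builds the traces, and states the precise result as Theorem~\ref{thm:precise}. In Section~\ref{sec:sw} we distinguish the traces smoothly. In Section~\ref{sec:refinements} we find the homeomorphisms and Stein structures, compute the Alexander polynomial, and deduce Theorems~\ref{thm:main}--\ref{thm:stein}.

\subsection*{Conventions}
Manifolds are smooth and oriented. When we say that two traces are not diffeomorphic, we exclude diffeomorphisms of both orientations. We write $S^1=\R/2\pi\Z$, and $\tb(J)$ denotes the maximal Thurston--Bennequin number of a knot $J$.

\section{Constructions and examples}\label{sec:constructions}

After recalling some history in \S\ref{subsec:history}, we define the twist in \S\ref{subsec:twist} and the traces in \S\ref{subsec:handle}. We choose the attaching curve in \S\ref{subsec:symmetry}.

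\subsection{Historical constructions}\label{subsec:history}
Osoinach \cite{osoinach} produced infinitely many knots with the same $0$-surgery by \emph{annulus twisting}. One forms a band sum of the two boundary curves of an annulus, using a band that pierces the annulus, and then twists along the annulus. Abe, Jong, Omae, and Takeuchi \cite{ajot} showed that the resulting traces are all diffeomorphic when the annulus is a Hopf band. This was extended to other framings in \cite{ajlo}. Four-dimensional versions of the annulus twist appear in \cite{abe-tange,park}.

The exotic pairs in \cite{akbulut,yasui,hmp} are related by cork twists. Gompf \cite{gompf:corks} obtained corks of infinite order by twisting along a torus in the boundary. Regluing by a boundary diffeomorphism does not change the abstract 4-manifold, however. The invertible cobordisms that Akbulut and Ruberman \cite{akbulut-ruberman} attach to remedy this add more handles. Finally, the fillings in \cite{akbulut-yasui} come from logarithmic transformations on Stein handlebodies, which is close in spirit to what follows.

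\subsection{Twisting along a torus}\label{subsec:twist}
Let $N=T^2\times D^2$, viewed as the unit cotangent disk bundle of $T^2$, and let $T=T^2\times\{0\}$. Then $N$ is a Stein domain. Its boundary $T^3$ has coordinates $(x,y,\theta)$ and contact form
\[
\alpha=\cos\theta\,dx+\sin\theta\,dy .
\]
We orient $T^3$ by $\alpha\wedge d\alpha=-dx\wedge dy\wedge d\theta$. Write $a,b,m\in H_1(T^3)$ for the classes of the $x$-, $y$-, and $\theta$-circles, so that $m$ is the meridian of $T$. Every linear circle in $T^3$ has a \emph{product framing}, given by its nearby translates.

Fix a knot $J\subset S^3$ and an integer $r$. Let $c$ be the $y$-circle $\{x=0,\ \theta=0\}$, and let $c_J$ be the result of tying a small copy of $J$ in $c$. The product framing of $c$ and the Seifert framing of $J$ determine a reference framing of $c_J$. Set
\[
R=N\cup(\text{a 2-handle along $c_J$ with framing $r$}),\qquad B=\partial R .
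\]
We take the attaching region to lie in $\{|x|<\pi/4,\ |\theta|<\pi/4\}$.

Choose a smooth function $g\colon[0,2\pi]\to\R$ equal to $0$ for $\theta\le 3\pi/4$ and to $2\pi$ for $\theta\ge5\pi/4$. The \emph{torus twist} is the diffeomorphism
\[
f(x,y,\theta)=(x,\ y+g(\theta),\ \theta)
\]
of $T^3$. Its support misses the attaching region of the handle, so it also defines a diffeomorphism of $B$, which we again call $f$. The torus
\[
\Sigma=\{x=\pi\}
\]
misses the attaching region too, so it lies in $B$. Note that $f(\Sigma)=\Sigma$.

\subsection{Attaching a handle across the torus}\label{subsec:handle}
Let $\eta\subset B$ be a knot. Fix any reference framing on $\eta$, so that its framings are labeled by integers $j$. Let $V$ be the cobordism obtained from $B\times[0,1]$ by attaching a 2-handle along $\eta\times\{1\}$ with framing $j$, and let $Y$ be its outgoing boundary. For $k\in\Z$, define
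\[
X_k=R\cup_{f^k}V,
\]
where $p\in\partial R$ is glued to $(f^k(p),0)$. Thus $\partial X_k=Y$ for every $k$, and $X_k$ is obtained from $R$ by attaching a 2-handle along $f^{-k}(\eta)$.

\begin{proposition}\label{prop:trace}
If $\eta$ meets $\Sigma$ transversely in a single point, then every $X_k$ is the $0$-trace of a knot $K_k\subset S^3$.
\end{proposition}

\begin{proof}
Since $f$ preserves $\Sigma$, the knot $\eta_k=f^{-k}(\eta)$ also meets $\Sigma$ transversely in one point $(\pi,y_0,\theta_0)$. Choose a short interval $I=[\pi-\varepsilon,\pi+\varepsilon]$. After an isotopy, the part of $\eta_k$ with $x\in I$ is the arc $I\times\{y_0\}\times\{\theta_0\}$.

Let $W$ be the closure of the complement of $I\times S^1\times D^2$ in $R$. It is obtained from a copy of $S^1\times B^3$ by attaching a 2-handle along $c_J$. This curve crosses a sphere $\{y=\text{const}\}$ exactly once, so $W$ is a 4-ball.

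Split the $y$-circle into two arcs $I_1$ and $I_2$, with $y_0$ in the interior of $I_1$, and put $H_i=I\times I_i\times D^2$. Then $H_1$ is a 1-handle attached to $W$ along $\partial I\times I_1\times D^2$. The piece $H_2$ is a 2-handle attached to $W\cup H_1$ along $\partial(I\times I_2)\times D^2$. We have $R=W\cup H_1\cup H_2$.

The knot $\eta_k$ is disjoint from $H_2$, so it lies in $\partial(W\cup H_1)$. There it meets the belt sphere $\{\pi\}\times\partial(I_1\times D^2)$ of $H_1$ transversely in one point. The 2-handle along $\eta_k$ therefore cancels $H_1$, and $X_k$ is a 4-ball with the single 2-handle $H_2$ attached.

It remains to find the framing. As $X_k$ is built from $N$ by adding 2-handles, the map $H_2(N)\to H_2(X_k)\cong\Z$ is injective with free cokernel. So $[T]$ generates $H_2(X_k)$. Since $T\cdot T=0$, the framing is zero.
\end{proof}

\begin{remark}\label{rem:annulus}
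The proof also describes the knots. The circles $\partial I\times S^1\times\{0\}\subset\partial W$ are two parallel copies of $J$, with framing $r$. They cobound an annulus $A$, formed from the part of the torus $\{\theta=\pi\}$ that lies in $\partial W$ together with two radial collars. The knot $K_k$ is their band sum along the arc $\eta_k\cap\partial W$. The map $f^{-k}$ wraps this arc $k$ times around the core of $A$ wherever it pierces $A$. So the $K_k$ form one of Osoinach's families of annulus twists.
\end{remark}

\subsection{Removing boundary symmetries}\label{subsec:symmetry}
If $\eta$ misses the support of $f$, then all the $X_k$ are diffeomorphic. We choose $\eta$ at the other extreme, using two results of Myers \cite{myers}.

A compact connected orientable 3-manifold is \emph{excellent} if it is irreducible and boundary-irreducible, is not a ball, contains a two-sided proper incompressible surface, and has the property that every proper incompressible surface of Euler characteristic zero is boundary-parallel. Myers proves the following.
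\begin{enumerate}[label=(M\arabic*)]
\item In a compact connected orientable 3-manifold with no sphere boundary components, every proper arc is homotopic rel.\ endpoints to a proper arc with excellent exterior \cite[Theorem~1.1]{myers}.
\item Let $F$ be a two-sided proper surface in a compact connected 3-manifold $E$, each component of $F$ having negative Euler characteristic. Let $E'$ be the result of cutting $E$ along $F$. Suppose that each component of $E'$ is excellent. Suppose also that the two copies of $F$, and the closure of their complement in $\partial E'$, are incompressible in $E'$. Then $E$ is excellent \cite[Lemma~2.1]{myers}.
\end{enumerate}

\begin{lemma}\label{lem:eta}
There is a knot $\eta\subset B$ that meets $\Sigma$ transversely in one point, is homotopic in $B$ to the $x$-circle $\{y=0,\ \theta=\pi/2\}$, and has hyperbolic complement. For all but finitely many framings $j$, the resulting manifold $Y$ is hyperbolic.
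\end{lemma}

\begin{proof}
Cutting $B$ along $\Sigma$ gives a connected manifold bounded by two tori. The given $x$-circle becomes an arc joining them. By (M1), we can homotope this arc rel.\ endpoints so that its exterior $E'$ is excellent. Regluing $\Sigma$ closes the arc up to a knot $\eta$ with the first two properties.

The exterior $E$ of $\eta$ contains the once-punctured torus $F=\Sigma\cap E$, and cutting $E$ along $F$ gives $E'$. The boundary of $E'$ is an incompressible genus-2 surface. It is the union of the two copies of $F$ and an annulus, and each of these three pieces is $\pi_1$-injective in it. So (M2) applies, and $E$ is excellent. By Thurston's hyperbolization and Dehn surgery theorems \cite{thurston}, the interior of $E$ is hyperbolic, as are all but finitely many of its Dehn fillings.
\end{proof}

We can now state the precise form of our results.

\begin{theorem}\label{thm:precise}
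Let $J$ be any knot, let $r\le\tb(J)-1$, and choose $\eta$ as in Lemma~\ref{lem:eta}. If $j$ is sufficiently negative, then $Y$ is hyperbolic and the $0$-traces $X_k$ of the knots $K_k$ have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Each diffeomorphism type occurs for only finitely many $k$.
\item At most two homeomorphism types occur.
\item If $r=0$, then every $K_k$ has Alexander polynomial $1$.
\item Every $X_k$ is a Stein filling of the same contact structure on $Y$.
\end{enumerate}
\end{theorem}

\section{Obstructions from Seiberg--Witten theory}\label{sec:sw}

\subsection{Seiberg--Witten preliminaries}\label{subsec:prelim}
Let $Z$ be a closed 4-manifold with $b_2^+(Z)\ge2$. We write $\sw(Z,\mathfrak t)$ for the Seiberg--Witten invariant of a spin$^c$ structure $\mathfrak t$ of formal dimension zero, and set it equal to $0$ for all other $\mathfrak t$. Only finitely many of these integers are nonzero, and a change of homology orientation affects only their signs. Hence
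\[
\|Z\|=\sum_{\mathfrak t}|\sw(Z,\mathfrak t)|
\]
is an invariant of the oriented diffeomorphism type of $Z$.

Suppose that $M$ is a compact 4-manifold with boundary $T^3$. For a primitive class $\gamma\in H_1(T^3)$, let $M(\gamma)$ be the closed manifold obtained by gluing in $T^2\times D^2$ with its meridian sent to $\gamma$. We use the following three theorems.

\begin{theorem}[{Morgan--Mrowka--Szab\'o \cite[Theorem~1.1]{mms}}]\label{thm:mms}
Suppose that $b_2^+(M)\ge2$. Let $\mathfrak s$ be a spin$^c$ structure on $M$ whose first Chern class vanishes on $\partial M$. Let $S(\gamma)$ be the sum of $\sw(M(\gamma),\mathfrak t)$ over all $\mathfrak t$ that restrict to $\mathfrak s$. Then, for suitable homology orientations,
\[
S(n_1a+n_2b+n_3m)=n_1S(a)+n_2S(b)+n_3S(m)
\]
whenever $n_1a+n_2b+n_3m$ is primitive.
\end{theorem}

\begin{theorem}[{Lisca--Mati\'c \cite{lisca-matic}}]\label{thm:lm}
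Every Stein domain of complex dimension two embeds holomorphically in a smooth projective surface with ample canonical bundle.
\end{theorem}

\begin{theorem}[{Witten; see \cite[Chapter~7]{morgan}}]\label{thm:witten}
On a minimal surface of general type with $b_2^+\ge2$, the Seiberg--Witten invariant is $\pm1$ on the canonical spin$^c$ structure and its conjugate, and is zero on every other spin$^c$ structure.
\end{theorem}

We also recall how Stein structures extend over handles \cite{eliashberg,gompf:stein}. Suppose a 2-handle is attached to a Stein domain along a Legendrian knot, with framing one less than the contact framing. Then the result is a Stein domain, and its contact boundary is obtained by Legendrian surgery. Every knot has a Legendrian representative, and stabilizing lowers the contact framing by one. So every sufficiently negative framing on a given knot can be realized in this way. Finally, taking a connected sum with a local Legendrian knot $\Lambda$ changes the contact framing by $\operatorname{tb}(\Lambda)+1$.

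\subsection{Main computation}\label{subsec:computation}
We first interpret the twist as a torus surgery. Write $R=N\cup U$, where $U$ is the cobordism from $T^3$ to $B$ obtained by attaching the handle along $c_J$ to $T^3\times[0,1]$. Let $C=U\cup_{\id}V$. This is a cobordism from $T^3$ to $Y$ that does not depend on $k$.

\begin{lemma}\label{lem:surgery}
There is a diffeomorphism $X_k\cong N\cup_{f^k}C$ that is the identity on $Y$. The gluing map sends the meridian of $N$ to $m+kb$.
\end{lemma}

\begin{proof}
The support of $f$ misses the attaching region of the handle in $U$. So $f\times\id$ on $T^3\times[0,1]$ extends by the identity to a diffeomorphism $F$ of $U$, which restricts to $f$ at both ends. The identity on $N$, the map $F^k$ on $U$, and the identity on $V$ fit together to give
\[
N\cup_{\id}U\cup_{f^k}V\ \cong\ N\cup_{f^k}U\cup_{\id}V .
\]
The last assertion holds because $f_*(m)=m+b$ and $f_*(b)=b$.
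\end{proof}

As in \cite{hkmps}, we compare these manifolds with the filling that kills the direction of the twist. Let $\varphi(x,y,\theta)=(-x,\theta,y)$. This is an orientation-preserving involution of $T^3$ that exchanges $m$ and $b$. Set
\[
X_\infty=N\cup_\varphi C .
\]

\begin{lemma}\label{lem:infty}
Suppose that $r\le\tb(J)-1$. For all sufficiently negative $j$, the Stein structure on $N$ extends over $X_\infty$. Moreover, $[T]$ has infinite order in the second homology of any 4-manifold containing $X_\infty$.
\end{lemma}

\begin{proof}
The manifold $X_\infty$ is obtained from $N$ by attaching a 2-handle along $\varphi(c_J)$ with framing $r$, and then a 2-handle along $\eta$ with framing $j$. Here we use that $\varphi$ is linear and orientation-preserving, so that it preserves product framings and the type of the local knot.

The curve $\varphi(c)$ is the $\theta$-circle $\{x=y=0\}$, which is Legendrian. Along it, the contact planes are spanned by $\partial_\theta$ and $-\sin\theta\,\partial_x+\cos\theta\,\partial_y$. The second vector makes one full turn, which is left-handed for the orientation $-dx\wedge dy\wedge d\theta$. So the contact framing of $\varphi(c)$ is $-1$ relative to the product framing. Summing with a Legendrian representative of $J$ of maximal Thurston--Bennequin number gives a Legendrian representative of $\varphi(c_J)$ with contact framing
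\[
-1+\tb(J)+1=\tb(J)\ \ge\ r+1 .
\]
After stabilizing if necessary, the Stein structure extends over the first handle. The boundary is now $B$, with some contact structure. The Stein structure extends over the handle along $\eta$ once $j$ is sufficiently negative.

For the last statement, the circle $\varphi(c)$ bounds a meridian disk of $N$. Joining this disk to a Seifert surface for the local knot, and capping with the core of the first handle, gives a closed surface in $X_\infty$. It meets $T$ transversely in one point.
\end{proof}

\begin{proposition}\label{prop:growth}
Under the hypotheses of Lemma~\ref{lem:infty}, there are a compact 4-manifold $Q$ with $\partial Q=-Y$ and a constant $d$ such that the closed manifolds $Z_k=X_k\cup_YQ$ satisfy $b_2^+(Z_k)\ge2$ and
\[
\|Z_k\|\ \ge\ |k|-d\qquad\text{for all }k\in\Z .
\]
\end{proposition}

\begin{proof}
Let $P$ be the $2$-trace of the positive torus knot $T_{2,5}$. It is a Stein domain because $\tb(T_{2,5})=3$, and it has $b_2^+=1$. By Theorem~\ref{thm:lm}, the Stein domain $X_\infty\natural P\natural P$ embeds holomorphically in a projective surface $Z$ whose canonical class $\kappa$ is ample. In particular, $Z$ is a minimal surface of general type and $\kappa^2>0$.

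Let $Q$ be the closure of $Z\setminus X_\infty$, and let $M=C\cup_YQ$ be the closure of $Z\setminus N$. Both copies of $P$ lie in $Q$, so $b_2^+(M)\ge2$. By construction and Lemma~\ref{lem:surgery},
\[
M(b)=Z\qquad\text{and}\qquad M(m+kb)=Z_k .
\]

Let $\mathfrak t$ be the canonical spin$^c$ structure on $Z$, and let $\mathfrak s$ be its restriction to $M$. The tangent bundle of $N$ is the complexification of a trivial real bundle, so $c_1(\mathfrak t)=-\kappa$ vanishes on $N$ and hence on $\partial M$. Thus Theorem~\ref{thm:mms} applies to $\mathfrak s$.

We claim that $S(b)=\pm1$. Since $H^2(Z,M)\cong H_2(N)=\Z[T]$, the extensions of $\mathfrak s$ over $Z$ are the spin$^c$ structures $\mathfrak t+i\PD[T]$ with $i\in\Z$. They are distinct, because $[T]$ has infinite order by Lemma~\ref{lem:infty}. If one of them were the conjugate of $\mathfrak t$, then comparing first Chern classes would give $\kappa=i\PD[T]$ in rational cohomology. That would force $\kappa^2=0$, a contradiction. By Theorem~\ref{thm:witten}, only $i=0$ contributes to the sum, which proves the claim.

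Now put $d=|S(m)|$. Theorem~\ref{thm:mms} gives
\[
\|Z_k\|\ \ge\ |S(m+kb)|\ =\ |S(m)+kS(b)|\ \ge\ |k|-d. \qedhere
\]
\end{proof}

\subsection{From relative to absolute}\label{subsec:absolute}

\begin{proof}[Proof of Theorem~\ref{thm:precise}\textup{(a)}]
Take $j$ negative enough that $Y$ is hyperbolic and Proposition~\ref{prop:growth} holds. By Mostow rigidity, $\pi_1(Y)$ has finite outer automorphism group. As $b_1(Y)=1$, the manifold $Y$ is Haken, so homotopic diffeomorphisms of $Y$ are isotopic \cite{waldhausen}. Hence $Y$ has only finitely many isotopy classes of diffeomorphisms, counting both orientations.

Suppose that there were diffeomorphisms $\psi_k\colon X_{k_0}\to X_k$ for a fixed $k_0$ and infinitely many $k$. After passing to an infinite subset of these $k$, we may assume that the restrictions $\psi_k|_Y$ are all isotopic. For $k$ and $l$ in this subset, the map $\psi_l\circ\psi_k^{-1}\colon X_k\to X_l$ is then isotopic to the identity on $Y$. We can adjust it in a collar so that it equals the identity there. Extending by the identity on $Q$ gives an orientation-preserving diffeomorphism $Z_k\to Z_l$. So $\|Z_k\|$ is constant on an infinite set of integers $k$, which contradicts Proposition~\ref{prop:growth}.
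\end{proof}

\section{Topological and Stein refinements}\label{sec:refinements}

\subsection{Homeomorphisms and Alexander polynomials}\label{subsec:top}
We use the following consequence of Boyer's classification \cite{boyer}, as formulated in \cite{manolescu-piccirillo}. An orientation-preserving diffeomorphism between the boundaries of two $0$-traces $X$ and $X'$ extends to a homeomorphism $X\to X'$ if and only if the closed manifold $X\cup-X'$ that it defines has even intersection form.

\begin{proof}[Proof of Theorem~\ref{thm:precise}\textup{(b)}]
A $0$-trace has a unique spin structure, and $Y$ has exactly two. If $X_k$ and $X_l$ induce the same one on $Y$, then $X_k\cup_Y-X_l$ is spin, so its intersection form is even. The identity map of $Y$ then extends to a homeomorphism $X_k\to X_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:precise}\textup{(c)}]
The coordinate $\theta$ has degree zero on the meridian and longitude of $c_J$, so it defines an epimorphism $\pi_1(B)\to\Z$. This vanishes on $\eta$, which is homotopic to an $x$-circle. So it also defines an epimorphism $\pi_1(Y)\to\Z$, which must be the abelianization. We compute the homology of the corresponding infinite cyclic covers, writing $\Lambda=\Z[t^{\pm1}]$. It suffices to show that $H_1(Y;\Lambda)=0$, as this is the Alexander module of every $K_k$.

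We start with $B$. Tying $J$ in $c$ replaces a solid torus in the exterior of $c$ by the exterior of $J$. This piece lifts homeomorphically to the cover and has the homology of a solid torus, so we may assume that $J$ is trivial. The exterior of $c$ is then the product of the $y$-circle and a punctured torus. Its cover is the product of the $y$-circle and an infinite cylinder with one hole in each period. The first homology of this cover is $\Z b\oplus\Lambda a$. Surgery with framing $r=0$ kills $b$. Thus $H_1(B;\Lambda)\cong\Lambda$, and it is generated by a lift of $\eta$.

Let $E$ be the exterior of $\eta$, and consider the exact sequence
\[
H_2(B;\Lambda)\longrightarrow H_2(B,E;\Lambda)\cong\Lambda\longrightarrow H_1(E;\Lambda)\longrightarrow H_1(B;\Lambda)\longrightarrow0 .
\]
Under Poincar\'e duality, the first map is evaluation of $H^1(B;\Lambda)$ on the lift of $\eta$. The module $H_0(B;\Lambda)=\Lambda/(t-1)$ has projective dimension one. So the universal coefficient spectral sequence shows that $H^1(B;\Lambda)\to\Hom_\Lambda(H_1(B;\Lambda),\Lambda)$ is onto, and hence the first map is onto. It follows that $H_1(E;\Lambda)\cong H_1(B;\Lambda)$ is generated by a lift of any longitude of $\eta$. The surgery that produces $Y$ kills such a lift, so $H_1(Y;\Lambda)=0$.
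\end{proof}

\subsection{Stein fillings}\label{subsec:stein}
Here we use a Stein structure on $R$, which is different from the one used in Lemma~\ref{lem:infty}.

\begin{proof}[Proof of Theorem~\ref{thm:precise}\textup{(d)}]
The circle $c$ is Legendrian for $\alpha$. The contact planes are constant along it, so its contact framing is the product framing. Hence $c_J$ has a Legendrian representative near $c$ with contact framing $\tb(J)+1\ge r+1$. The Stein structure on $N$ therefore extends over $R$. Let $\xi$ be the induced contact structure on $B$. It equals $\ker\alpha$ away from the attaching region of the handle.

We next isotope $f$ to a contactomorphism. Let $\rho$ be a bump function supported in $[3\pi/4,5\pi/4]$, symmetric about $\pi$, and scaled so that $-\int\rho\cos\theta\,d\theta=2\pi$. Define
\[
g_1(\theta)=\int_0^\theta\rho(s)\sin s\,ds,\qquad g_2(\theta)=-\int_0^\theta\rho(s)\cos s\,ds .
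\]
Both functions vanish for $\theta\le3\pi/4$. For $\theta\ge5\pi/4$ we have $g_2=2\pi$, and $g_1=0$ by symmetry. So
\[
\hat f(x,y,\theta)=(x+g_1(\theta),\ y+g_2(\theta),\ \theta)
\]
defines a diffeomorphism of $B$. Linear interpolation between $(g_1,g_2)$ and $(0,g)$ is an isotopy from $\hat f$ to $f$. Moreover,
\[
\hat f^*\alpha=\alpha+(g_1'\cos\theta+g_2'\sin\theta)\,d\theta=\alpha ,
\]
so $\hat f$ is a contactomorphism of $(B,\xi)$.

For $j$ sufficiently negative, isotope $\eta$ to a Legendrian knot in $(B,\xi)$ with contact framing $j+1$. Attaching a Stein 2-handle to $R$ along $\hat f^{-k}(\eta)$ gives a Stein domain diffeomorphic to $X_k$. The map $\hat f^k$ identifies its contact boundary with the Legendrian surgery on $\eta$, which does not depend on $k$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:slice}, and~\ref{thm:stein}]
Apply Theorem~\ref{thm:precise} with $J$ the right-handed trefoil and $r=0$, which is allowed because $\tb(J)=1$. By (b), infinitely many of the $X_k$ are homeomorphic to one another. By (a), these represent infinitely many diffeomorphism types, and we choose one $k$ for each type. The corresponding knots have Alexander polynomial $1$ by (c), so they are topologically slice \cite{freedman-quinn}. Their common $0$-surgery $Y$ is hyperbolic, and (d) supplies the Stein structures.
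\end{proof}

\subsection{Further examples and discussion}\label{subsec:discussion}

\begin{remark}
The hypothesis $r\le\tb(J)-1$ cannot be weakened to $r\le\tb(J)$. When $J$ is the unknot and $r=-1$, the annulus in Remark~\ref{rem:annulus} is a Hopf band, and the traces are all diffeomorphic by \cite{ajot}.
\end{remark}

\begin{remark}
When $J$ is the unknot and $r=-2$, there is a more classical choice of cap. Glue $N$ to the complement of a regular fiber in an elliptic $K3$ surface so that $c$ becomes the meridian of the fiber. A section supplies the handle along $c$. The complement $Q'$ of the resulting copy of $R$ is simply connected, and $R\cup_{f^k}Q'$ is the logarithmic transform of $K3$ with multiplicity $|k|$. The knot $\eta$ bounds an immersed disk in $Q'$. After blowing up, it bounds an embedded disk with any sufficiently negative framing. So $X_k$ embeds in a blowup of this logarithmic transform, with complement independent of $k$.
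\end{remark}

\begin{remark}
The minimal genus function does not distinguish our examples. Every nonzero class in $H_2(X_k)=\Z[T]$ is represented by a torus in $N$, namely the product of a circle and a closed braid. No such class is represented by a sphere, by the adjunction inequality for Stein domains \cite[\S11.4]{gompf-stipsicz}.
\end{remark}

Our argument is specific to framing zero, because the twisting torus has square zero and generates the second homology. It does not decide whether $n$-traces with $n\ne0$, or Mazur manifolds, come in infinite exotic families. Nor does it decide whether the knots $K_k$ represent infinitely many smooth concordance classes.

\begin{thebibliography}{AJOT13}

\bibitem[AJLO15]{ajlo}
T.~Abe, I.~D.~Jong, J.~Luecke, and J.~Osoinach.
Infinitely many knots admitting the same integer surgery and a four-dimensional extension.
\emph{Int. Math. Res. Not.}, no.~22:11667--11693, 2015.

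\bibitem[AJOT13]{ajot}
T.~Abe, I.~D.~Jong, Y.~Omae, and M.~Takeuchi.
Annulus twist and diffeomorphic 4-manifolds.
\emph{Math. Proc. Cambridge Philos. Soc.}, 155:219--235, 2013.

\bibitem[AT16]{abe-tange}
T.~Abe and M.~Tange.
A construction of slice knots via annulus twists.
\emph{Michigan Math. J.}, 65:573--597, 2016.

\bibitem[Akb91]{akbulut}
S.~Akbulut.
An exotic 4-manifold.
\emph{J. Differential Geom.}, 33:357--361, 1991.

\bibitem[AR16]{akbulut-ruberman}
S.~Akbulut and D.~Ruberman.
Absolutely exotic compact 4-manifolds.
\emph{Comment. Math. Helv.}, 91:1--19, 2016.

\bibitem[AY14]{akbulut-yasui}
S.~Akbulut and K.~Yasui.
Infinitely many small exotic Stein fillings.
\emph{J. Symplectic Geom.}, 12:673--684, 2014.

\bibitem[Boy86]{boyer}
S.~Boyer.
Simply-connected 4-manifolds with a given boundary.
\emph{Trans. Amer. Math. Soc.}, 298:331--357, 1986.

\bibitem[Eli90]{eliashberg}
Y.~Eliashberg.
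Topological characterization of Stein manifolds of dimension $>2$.
\emph{Internat. J. Math.}, 1:29--46, 1990.

\bibitem[FQ90]{freedman-quinn}
M.~H.~Freedman and F.~Quinn.
\emph{Topology of 4-manifolds}.
Princeton University Press, 1990.

\bibitem[Gom91]{gompf:nuclei}
R.~E.~Gompf.
Nuclei of elliptic surfaces.
\emph{Topology}, 30:479--511, 1991.

\bibitem[Gom98]{gompf:stein}
R.~E.~Gompf.
Handlebody construction of Stein surfaces.
\emph{Ann. of Math. (2)}, 148:619--693, 1998.

\bibitem[Gom17]{gompf:corks}
R.~E.~Gompf.
Infinite order corks.
\emph{Geom. Topol.}, 21:2475--2484, 2017.

\bibitem[GS99]{gompf-stipsicz}
R.~E.~Gompf and A.~I.~Stipsicz.
\emph{4-manifolds and Kirby calculus}.
Amer. Math. Soc., 1999.

\bibitem[HKMPS22]{hkmps}
K.~Hayden, S.~Kim, M.~Miller, J.~Park, and I.~Sundberg.
Seifert surfaces in the 4-ball.
arXiv:2205.15283, 2022.

\bibitem[HMP21]{hmp}
K.~Hayden, T.~E.~Mark, and L.~Piccirillo.
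Exotic Mazur manifolds and knot trace invariants.
\emph{Adv. Math.}, 391:107994, 2021.

\bibitem[HW26]{hom-wan}
J.~Hom and S.~Wan.
Heegaard Floer knot trace invariants, exotic 4-manifolds, and symplectic obstructions.
arXiv:2608.09734, 2026.

\bibitem[KS13]{kalmar-stipsicz}
B.~Kalm\'ar and A.~I.~Stipsicz.
Singular maps on exotic 4-manifold pairs.
\emph{Algebr. Geom. Topol.}, 13:1709--1731, 2013.

\bibitem[LM97]{lisca-matic}
P.~Lisca and G.~Mati\'c.
Tight contact structures and Seiberg--Witten invariants.
\emph{Invent. Math.}, 129:509--525, 1997.

\bibitem[MP23]{manolescu-piccirillo}
C.~Manolescu and L.~Piccirillo.
From zero surgeries to candidates for exotic definite 4-manifolds.
\emph{J. Lond. Math. Soc. (2)}, 108:2001--2036, 2023.

\bibitem[Mor96]{morgan}
J.~W.~Morgan.
\emph{The Seiberg--Witten equations and applications to the topology of smooth four-manifolds}.
Princeton University Press, 1996.

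\bibitem[MMS97]{mms}
J.~W.~Morgan, T.~S.~Mrowka, and Z.~Szab\'o.
Product formulas along $T^3$ for Seiberg--Witten invariants.
\emph{Math. Res. Lett.}, 4:915--929, 1997.

\bibitem[Mye93]{myers}
R.~Myers.
Excellent 1-manifolds in compact 3-manifolds.
\emph{Topology Appl.}, 49:115--127, 1993.

\bibitem[Oso06]{osoinach}
J.~K.~Osoinach.
Manifolds obtained by surgery on an infinite number of knots in $S^3$.
\emph{Topology}, 45:725--733, 2006.

\bibitem[Par18]{park}
J.~Park.
A construction of slice knots via annulus modifications.
\emph{Topology Appl.}, 238:1--19, 2018.

\bibitem[RW24]{ren-willis}
Q.~Ren and M.~Willis.
Khovanov homology and exotic 4-manifolds.
arXiv:2402.10452, 2024.

\bibitem[ST26]{sinha-tsypin}
S.~Sinha and A.~Tsypin.
Exotic knot traces and the epsilon-invariant.
arXiv:2609.29432, 2026.

\bibitem[Thu82]{thurston}
W.~P.~Thurston.
Three-dimensional manifolds, Kleinian groups and hyperbolic geometry.
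\emph{Bull. Amer. Math. Soc. (N.S.)}, 6:357--381, 1982.

\bibitem[Wal68]{waldhausen}
F.~Waldhausen.
On irreducible 3-manifolds which are sufficiently large.
\emph{Ann. of Math. (2)}, 87:56--88, 1968.

\bibitem[Yas15]{yasui}
K.~Yasui.
Corks, exotic 4-manifolds and knot concordance.
arXiv:1505.02551, 2015.

\end{thebibliography}

\end{document}
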